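# Vojta's height inequality over function fields for varieties of maximal quasi-Albanese dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Vojta's height inequality, with counting function truncated at level one, for every variety over a function field of characteristic zero that maps generically finitely to a semiabelian variety. The error term is linear in the discriminant and in the number of places at which the point meets the boundary. The inequality holds for algebraic points of all degrees and uniformly in families, with no hypothesis of isotriviality or general position. It implies the Lang–Vojta conjecture for these varieties and for all surfaces of logarithmic irregularity at least two.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $0$. A smooth variety has *maximal quasi-Albanese dimension* if, over an algebraic closure of its ground field, each component has a morphism to a semiabelian variety that is generically finite onto its image. SNC means simple normal crossings.

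Let $B$ be a smooth projective curve over $k$, let $X$ be a smooth projective variety over $k(B)$, and let $D$ be an SNC divisor on $X$. Fix a smooth projective model $\mathcal X\to B$ in which the closure $\mathcal D$ of $D$ is SNC. An algebraic point $P\notin D$ of degree $e$ gives a smooth projective curve $C$ and a morphism $\varphi:C\to\mathcal X$. Put
$$h_{\mathcal N}(P)=\frac{\deg\varphi^*\mathcal N}{e},\qquad N^{(1)}(D,P)=\frac{\#\varphi^{-1}\mathcal D}{e},\qquad d(P)=\frac{2g(C)}{e},$$
and let $h$ be the height for an ample bundle. Vojta's conjecture [V] predicts that
$$h_{K_X+D}\le N^{(1)}(D,\cdot)+d+\varepsilon h+O(1)$$
for points of bounded degree outside a proper closed subset.

### Results

**Theorem A.** *Let $D_0$ be a union of components of $D$, possibly empty, such that $X\setminus D_0$ has maximal quasi-Albanese dimension. For each $\varepsilon>0$ there are a constant $c$ and a proper closed $Z\subset X$ such that all algebraic points $P\notin Z$ satisfy*
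$$h_{K_X+D}(P)\le N^{(1)}(D,P)+\varepsilon h(P)+c\big(d(P)+N^{(1)}(D_0,P)+1\big).$$

This is the case $Y=B$ of the following theorem, after division by $e$.

**Theorem B.** *Let $\pi:\mathcal X\to Y$ be a surjective morphism of smooth projective $k$-varieties, with ample line bundles $\mathcal L$ on $\mathcal X$ and $\mathcal M$ on $Y$. Let $\mathcal D_0\le\mathcal D$ be SNC divisors on $\mathcal X$. Suppose that the generic fibre of $\mathcal X\setminus\mathcal D_0\to Y$ has maximal quasi-Albanese dimension. For each $\varepsilon>0$ there are a constant $c$ and a proper closed $Z\subset\mathcal X$ such that*
$$\deg\varphi^*(K_{\mathcal X}+\mathcal D)\le\#\varphi^{-1}\mathcal D+\varepsilon\deg\varphi^*\mathcal L+c\,r(\varphi)$$
*for every smooth projective curve $C$ and every $\varphi:C\to\mathcal X$ with $\varphi(C)\not\subset Z$. Here*
$$r(\varphi)=g(C)+1+\#\varphi^{-1}\mathcal D_0+\deg(\pi\varphi)^*\mathcal M .$$

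**Corollary C (Lang–Vojta conjecture).** *Suppose that $K_X+D$ is big, and that either*

1. *$X\setminus D$ has maximal quasi-Albanese dimension, or*
2. *$X$ is a geometrically connected surface and $h^0(\Omega^1_X(\log D))\ge2$.*

*Then $h(P)\le c\,(d(P)+N^{(1)}(D,P)+1)$ for all algebraic points outside a proper closed subset.*

Case 2 covers every complement of log general type of a plane curve with at least three components, whatever its singularities.

For a semiabelian variety $G$ with split torus $T=\mathbb G_m^\rho$, put $\overline G=G\times^T(\mathbb P^1)^\rho$ and $\partial G=\overline G\setminus G$.

**Corollary D (gcd and abc).** *Let $G$ be defined over $k(B)$. Let $Z_0\subset\overline G$ be a closed subscheme of codimension at least $2$, and let $D_1\subset\overline G$ be a reduced divisor. Assume that neither contains a $G$-orbit. For each $\varepsilon>0$, both $h_{Z_0}(P)$ and $h_{D_1}(P)-N^{(1)}(D_1,P)$ are at most*
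$$\varepsilon h(P)+c\big(d(P)+N^{(1)}(\partial G,P)+1\big)$$
*for all algebraic points outside a proper closed subset.*

### Previous results and what is new

- **Curves.** McQuillan and Yamanoi proved Vojta's conjecture in dimension one (see [G2, §1.2]).
- **Constant varieties.** Yamanoi [Y2] treated constant projective varieties of maximal Albanese dimension. Dolce and Zucconi [DZ] give explicit constants for the blow-up of a constant abelian variety at a point.
- **Tori.** Corvaja–Zannier [CZ1, CZ2], Turchet [T] and Capuano–Turchet [CT] treated surfaces covering $\mathbb G_m^2$. Guo, Nguyen, Sun and Wang [GNSW] proved the abc inequality for tori. They also proved the Lang–Vojta conjecture for finite covers of $\mathbb G_m^n$ under a position hypothesis on the branch divisor. Orbifold versions are in [GGW].
- **Non-constant abelian varieties.** Xie–Yuan [XY] and Gao [G1] proved the geometric Bombieri–Lang conjecture for varieties finite over abelian varieties. Gao [G2] then proved the gcd and abc inequalities on abelian varieties. These results concern points rational over one fixed field, and do not control how the bounds depend on that field. Gao states that general algebraic points are not treated.

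Our results go further in three ways. They cover algebraic points of unbounded degree on non-constant varieties, with bounds linear in the discriminant; this extends [G1, G2] already in the abelian case. They cover all semiabelian varieties and all generically finite maps to them. They are also uniform in families.

The constant $c$ is ineffective, and we do not obtain the conjectured coefficient $1$ for $d(P)$ or for the contribution of $D_0$. When these two terms are bounded, Theorem A is exactly Vojta's inequality. This holds, for example, for all rational points when $X$ itself has maximal Albanese dimension.

The preprint [S] reports that Alpöge has announced a proof of Vojta's conjecture, with consequences over number fields. I have not seen a proof or a function field statement, and nothing here depends on it.

### Method

The key idea of [CZ1, T] is to differentiate an equation $y^2=f(u_1,u_2)$ in units. Since $u_i'/u_i$ has small height, this gives a second polynomial with small moving coefficients. Ramification forces the two polynomials to have many common zeros, and a gcd estimate forbids this.

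We replace $u'/u$ by jets, using Buium's construction of the Manin kernel [Bu]. The gcd estimate (§6) uses an auxiliary section on a jet space, an idea from Nevanlinna theory [Y1]. The passage from ramification to tangency also appears in [Y2, G1]. We bound multiplicities (§5) using the nilpotence of the residues of the Gauss–Manin connection. Small heights are handled by an ultraproduct, as in the globally valued fields of Ben Yaacov and Hrushovski.

Sections 2–7 prove Theorem B by contradiction.

## 2. The field of small functions

Suppose that Theorem B fails for some $\varepsilon$. Regard all the data as defined over a countable algebraically closed field $k_0\subset k$. Choose proper closed $k_0$-subsets $\mathcal D\subset Z_1\subset Z_2\subset\cdots$ of $\mathcal X$ such that every proper closed $k_0$-subset lies in some $Z_n$. There are maps $\varphi_n:C_n\to\mathcal X_k$, with image not in $Z_n$, such that
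$$\deg\varphi_n^*(K_{\mathcal X}+\mathcal D)>\#\varphi_n^{-1}\mathcal D+\varepsilon\ell_n+n\,r(\varphi_n),\qquad \ell_n:=\deg\varphi_n^*\mathcal L.\tag{2.1}$$
The left side is $O(\ell_n)$, so $r(\varphi_n)=o(\ell_n)$.

Choose a nonconstant $t_n\in k(C_n)$ of degree at most $g(C_n)+1$. Then $\sum_p|\operatorname{ord}_pdt_n|=o(\ell_n)$. Put $\Sigma_n=\varphi_n^{-1}\mathcal D_0\cup\operatorname{supp}(dt_n)$. By Riemann–Roch there is $s_n\in k(C_n)^\times$ of degree $o(\ell_n)$ with
$$\operatorname{ord}_ps_n\ge1+|\operatorname{ord}_pdt_n|\qquad(p\in\Sigma_n).\tag{2.2}$$

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits and the words "almost all" refer to it. Let $F^*\subset\Omega$ be the ultraproducts of the fields $k(C_n)\subset\overline{k(C_n)}$. They carry the derivation $\delta=(d/dt_n)$. The maps $\varphi_n$ embed $k_0(\mathcal X)$ in $F^*$.

Let $\mathcal V_n$ be the set of valuations of $\overline{k(C_n)}$ that extend some $\operatorname{ord}_p$, and let $\mathcal V$ be the ultraproduct of these sets. Each $v\in\mathcal V$ is a valuation of $\Omega$ with values in the ultrapower ${}^*\mathbb Q$. If $v$ lies over $(p_n)$, put $v(dt)=(\operatorname{ord}_{p_n}dt_n)$.

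An *internal function* $\psi:\mathcal V\to{}^*\mathbb Q$ is given by functions $\psi_n:\mathcal V_n\to\mathbb Q$, each induced by a finitely supported function on a finite cover $C_n'\to C_n$. With $e_p$ the ramification index, set
$$\int\psi=\lim\frac1{\ell_n\,[C_n':C_n]}\sum_{p\in C_n'}e_p\,\psi_n(p).$$
The product formula gives $\int v(a)=0$ for $a\in\Omega^\times$.

Define $h(a)=\int\max(0,-v(a))$, and call $a$ *small* if $h(a)=0$. By the usual height inequalities, the small elements form an algebraically closed field, as do the elements of finite height. Inside $F^*$ both classes are stable under $\delta$, because $\deg(da/dt_n)\le2\deg a+o(\ell_n)$. Elements of $k_0(\mathcal X)$ have finite height. Elements of $k_0(Y)$ are small, and so is $s=(s_n)$.

Let $F_1$ be the algebraic closure in $F^*$ of the differential field generated by $k_0(\mathcal X)$ and $s$. Let $K_1$ be its subfield of small elements. Put
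$$K=\overline{K_1}\subset\Omega,\qquad F=F_1K.$$
These are countable differential fields, and every element of $F$ has finite height.

Moreover, *$K$ is exactly the set of small elements of $F$.* Indeed, let $a\in F$ be small. Its minimal polynomial over $F^*$ has coefficients in $F_1$. Its roots all have the same height, so these coefficients lie in $K_1$.

Let $\Delta_v\subset{}^*\mathbb Q$ be the convex subgroup generated by $v(K^\times)$, and let $\Delta_v^+$ be the convex subgroup generated by $\Delta_v$ and $1$. The coarsenings
$$v^\circ=v\bmod\Delta_v,\qquad\bar v=v\bmod\Delta_v^+$$
are valuations trivial on $K$. Call $v$ *ordinary* if $\Delta_v=0$. If $v$ is not ordinary, it takes a nonzero value in ${}^*\mathbb Z$ on $K_1^\times$, so $1\in\Delta_v$ and $v^\circ=\bar v$. We write $O_w$ for the valuation ring of $w$ in $F$.

**Lemma 2.1.**

(a) *For every $v$ we have $v(dt)\in\Delta_v$, and $\bar v(\delta a)\ge\bar v(a)$ for all $a\in F$.*

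(b) *An ordinary $v$ does not lie over $(\Sigma_n)$. It satisfies $v(F^\times)\subset{}^*\mathbb Z$ and $\delta O_v\subset O_v$. If $a\in F^\times$ and $v(a)\ne0$, then $v(\delta a)=v(a)-1$.*

*Proof.* Puiseux expansion gives $v(\delta a)\ge v(a)-1-v(dt)$ for $a\neq0$, with equality exactly when $v(a)\ne0$. Together with (2.2), this proves (a).

If $v$ is ordinary, then $v(s)=0$. So $v$ does not lie over $(\Sigma_n)$, and $v(dt)=0$. For $b\in K$, the minimal polynomial of $b$ over $F^*$ has coefficients and discriminant in $K_1$, where $v$ is trivial. Thus $F^*(b)/F^*$ is unramified at $v$, and $v(F^\times)\subset{}^*\mathbb Z$. The remaining assertions follow from the first sentence of the proof. ∎

Write $\psi\lesssim\psi'$ if, for each $v$, the difference $\psi(v)-\psi'(v)$ is at most some element of $\Delta_v$.

**Lemma 2.2.** *Let $\psi$ be an internal function.*

(a) *If $\psi\lesssim0$, then $\int\psi\le0$.*

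(b) *If $\psi(v)\in\Delta_v^+$ for all $v$, then there is $\mu\in\mathbb N$ with $\psi(v)\le\mu$ for all ordinary $v$.*

*Proof.* Enumerate $K^\times=\{b_1,b_2,\dots\}$. In (a), the sets
$$\Big\{v:\psi(v)>\sum_{i\le\mu}|v(b_i)|\Big\}$$
are internal, decrease with $\mu$, and have empty intersection. Ultraproducts are countably saturated, so one of these sets is empty. By Łoś's theorem, the corresponding upper bound for $\psi_n$ holds on all of $\mathcal V_n$ for almost all $n$. Hence $\int\psi\le2\sum_{i\le\mu} h(b_i)=0$.

For (b), use the bound $\mu+\sum_{i\le\mu}|v(b_i)|$ in the same way. ∎

**Heights.** Let $X'$ be a projective $K$-variety with $K(X')\subset F$. Write a Cartier divisor as $D'=D_1-D_2$, where $\mathcal O(D_1)$ and $\mathcal O(D_2)$ are generated by finitely many global sections $a_j$ and $b_i$, viewed as rational functions. Put
$$\lambda_{D'}(v)=\min_iv(b_i)-\min_jv(a_j),\qquad h(D')=\int\lambda_{D'}\in\mathbb R.$$
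If $f$ is a local equation of $D'$ at the centre of $v^\circ$, then $\lambda_{D'}(v)\equiv v(f)$ modulo $\Delta_v$. The same holds for $\bar v$ and $\Delta_v^+$.

By Lemma 2.2(a) and the product formula, $h(D')$ depends only on the linear equivalence class of $D'$. It is additive, and it is nonnegative on effective divisors.

## 3. The Gauss–Manin connection

Let $G$ be a semiabelian variety over $K$. Let $H=H^1_{\rm dR}(G/K)$, and let $\nabla$ be its Gauss–Manin connection in the direction $\delta$. For $\Psi\in\bigwedge^pH\otimes_KF$, let $\bar v(\Psi)$ be the least valuation of its coordinates in a $K$-basis.

**Lemma 3.1.** *Let $\Psi\in\bigwedge^pH\otimes F$ and $\Theta\in\bigwedge^{p'}H\otimes F$ be nonzero, and let $a\in F$.*

(a) *If $\nabla\Psi=a\Psi$, then the line $F\Psi$ is defined over $K$.*

(b) *If $\bar v(\nabla\Psi-a\Psi)>\bar v(\Psi)$ and $\bar v(\nabla\Theta-a\Theta)>\bar v(\Theta)$, then $\bar v(\Psi)=\bar v(\Theta)$.*

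*Proof.* The group $G$ comes from an extension of an abelian scheme by a split torus over a smooth affine $k_0$-variety $S^\circ$ with $k_0(S^\circ)\subset K$. The Gauss–Manin connection of this family is regular, with quasi-unipotent local monodromy [D, K]. After a finite cover that trivializes the monodromy modulo $3$, the local monodromy is unipotent. We may pass to this cover because $K$ is algebraically closed.

Deligne's canonical extension [D, II.5] is then a vector bundle $\mathcal H$ on an SNC compactification $S$ of $S^\circ$. It carries an integrable logarithmic connection with nilpotent residues. (These results over $\mathbb C$ descend to $k_0$ by spreading out and specializing.)

For almost all $n$, the inclusion $k_0(S)\subset\Omega$ gives a map $\iota_n:C_n'\to S$ from a finite cover of $C_n$, sending the generic point into $S^\circ$. The residues of $\iota_n^*\mathcal H$ are integer combinations of commuting nilpotent matrices. They are therefore nilpotent, and the same holds on exterior powers.

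After enlarging $C_n'$, we can represent $\Psi$ by rational sections of $\iota_n^*\bigwedge^p\mathcal H$, and $a$ by rational functions on $C'_n$. Let $\nu_v(\Psi)$ be the order of these sections, normalized like $v$. This is an internal function of $v$. Finitely many open sets trivializing $\mathcal H$ cover $S$, and each frame gives a $K$-basis of $H$. So if $\Psi_i$ are the coordinates of $\Psi$ in a fixed $K$-basis,
$$\nu_v(\Psi)\equiv\min_iv(\Psi_i)\pmod{\Delta_v}.\tag{3.1}$$

Now work on the $n$-th curve at one valuation. Let $z$ be a uniformizer of $C_n$ there, and put $\nu=\nu_v(\Psi)$. Suppose that
$$\nu_v(\nabla\Psi-a\Psi)>\nu-1-v(dt).\tag{3.2}$$
Write $\Psi=z^\nu\Psi_0$ in a local frame, and put $\tilde a=a\,z\,dt/dz$. The operator $\nabla_{z\,d/dz}$ has an integral matrix whose reduction $\mathsf N$ is nilpotent. By (3.2), the vector $\tilde a\Psi_0-(\nu+\mathsf N)\Psi_0$ has positive order. Since $\Psi_0$ has nonzero reduction, $\tilde a$ is integral and its reduction is an eigenvalue of $\nu+\mathsf N$. Thus
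$$\text{the reduction of }\tilde a\text{ equals }\nu_v(\Psi).\tag{3.3}$$

In (a), condition (3.2) holds at every valuation. By (3.3), the residue of $a\,dt$ at $p\in C_n'$ is $e_p\nu_p(\Psi)$. The residue theorem gives $\int\nu_v(\Psi)=0$. Scale $\Psi$ so that one coordinate is $1$; this only changes $a$. Then (3.1) and Lemma 2.2 show that every coordinate is small, and so lies in $K$.

In (b), we have $1+v(dt)\in\Delta_v^+$. By (3.1), the hypotheses therefore give (3.2) at $v$ for both $\Psi$ and $\Theta$. Now (3.3) gives $\nu_v(\Psi)=\nu_v(\Theta)$. ∎

## 4. Differentiating a point

Let $T$ be the maximal torus of $G$, and let $A=G/T$. Call $y\in G(F)$ *integral* if $y\in G(O_v)$ for every ordinary $v$. Call it *generic* if it lies over the generic point of the $K$-variety $G$.

**Proposition 4.1.** *Let $y$ be integral. There exist, over $K$, a commutative extension $0\to W\to E\to G\to0$ of $G$ by a vector group, with Zariski dense torsion, and an $E$-torsor $V$ with an equivariant map $V\to G$. There also exist a derivation $\xi$ of $\mathcal O_V$ extending $\delta|_K$, and a point $Q\in V(F)$ over $y$. They have the following properties.*

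1. *We have $(\xi f)(Q)=\delta(f(Q))$, and $\xi$ commutes with translation by torsion points of $E$.*
2. *If $O\supset K$ is a $\delta$-stable valuation ring of $F$ and $y\in G(O)$, then $Q\in V(O)$.*
3. *The torus $T$ lifts to $E$, and the image of $Q$ lies in $(V/T)(O_{v^\circ})$ for every $v$.*

*Proof.* Let $J_jG$ be the $j$-th prolongation of $G$ over $(K,\delta)$ [Bu]. Its functions are generated by the formal derivatives of order at most $j$ of functions on $G$. It is a commutative extension of $G$ by a vector group.

Formal differentiation is a derivation $\xi$ on $\varprojlim J_jG$. For each differential $K$-algebra $O$ there is a homomorphism $\operatorname{jet}_j:G(O)\to J_jG(O)$, and
$$(\xi f)(\operatorname{jet}x)=\delta(f(\operatorname{jet}x)).$$
By functoriality, $\xi$ commutes with translation by jets of $K$-points.

Let $E_j$ be the Zariski closure of $\operatorname{jet}_j(G(K)_{\rm tors})$. It surjects onto $G$ with a vector group $W_j$ as kernel, and $J_jG/E_j$ is a vector group. Since torsion is dense in $E_j$, we have $\operatorname{Hom}(E_j,\mathbb G_a)=0$. Hence $W_j^\vee$ injects into $\operatorname{Ext}(G,\mathbb G_a)$, which has dimension $\dim A$. The surjections $E_{j+1}\to E_j$ have vector groups as kernels, so they are isomorphisms for large $j$. Let $E$ be this stable group.

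We have $J_j\mathbb G_m=\mathbb G_m\times\mathbb G_a^j$, with
$$\operatorname{jet}_ju=\big(u,\ \delta u/u,\ \dots,\ \delta^{j-1}(\delta u/u)\big).$$
So the closure of $\operatorname{jet}_j(T_{\rm tors})$ is a copy of $T$ in $E_j$.

We claim that $\operatorname{jet}_jy$ maps into $(J_jG/T)(O_{v^\circ})$ for every $v$. For ordinary $v$, this holds because $O_v$ is $\delta$-stable. Otherwise put $w=v^\circ=\bar v$. Since $A$ is proper and $T$-torsors over local rings are trivial, we can write $y=y_1+u$ with $y_1\in G(O_w)$ and $u\in T(F)$. By Lemma 2.1(a), $\operatorname{jet}_jy_1$ is an $O_w$-point, and the vector coordinates of $\operatorname{jet}_ju$ lie in $O_w$. This proves the claim.

By the claim and Lemma 2.2(a), the image of $\operatorname{jet}_jy$ in the vector group $J_jG/E_j$ has small coordinates. Therefore $V_j=\operatorname{jet}_jy+E_j$ is defined over $K$.

Put $V=\varprojlim V_j$, which equals $V_j$ for large $j$, and put $Q=\operatorname{jet}y$. The points $\operatorname{jet}(y+\zeta)$, with $\zeta$ torsion, are dense in $V_F$. If a function vanishes at all of them, so does its image under $\xi$. Hence $\xi$ preserves the ideal of $V$ and induces a derivation of $\mathcal O_V$. Properties 1–3 follow. ∎

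Let $\mathfrak n$ be the space of invariant $1$-forms on $V$, so that $\Omega^1_{V/K}=\mathfrak n\otimes\mathcal O_V$. The Lie derivative along $\xi$ commutes with a dense set of translations, so it preserves $\mathfrak n$.

Invariant forms are closed. No nonzero invariant form is exact, because a primitive would give a nonzero homomorphism $E\to\mathbb G_a$. Since $V\to G$ is an affine bundle, we obtain
$$\mathfrak n\subset H^1_{\rm dR}(V/K)=H.$$
The Lie derivative along any lift of $\delta$ induces the Gauss–Manin connection. Therefore
$$\nabla(df(Q))=d(\xi f)(Q)\quad\text{in }\mathfrak n\otimes F.$$

Let $x$ be a point in the closure of $Q$ whose maximal ideal $\mathfrak m\subset\mathcal O_{V,x}$ is $\xi$-stable. Take regular parameters $f_1,\dots,f_p$ at $x$. Their differentials are linearly independent modulo $\mathfrak m$. Write $\xi f_i=\sum_j a_{ij}f_j$ with $a_{ij}\in\mathcal O_{V,x}$. After evaluation at $Q$,
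$$\delta f_i=\sum_ja_{ij}f_j,\qquad\nabla df_i=\sum_ja_{ij}\,df_j+\sum_jf_j\,da_{ij}.\tag{4.1}$$

The next proof adapts the Gauss map argument of Pillay and Ziegler [PZ].

**Proposition 4.2.** *The closure over $K$ of an integral point $y$ is a translate of a semiabelian subvariety of $G$. If $y$ is generic, then $Q$ is generic in $V$.*

*Proof.* Let $V_1$ be the closure of $Q$, and let $x$ be its generic point. By property 1, $\mathfrak m$ is $\xi$-stable. Here $f_i(Q)=0$. So by (4.1), the nonzero vector $\Psi=df_1\wedge\dots\wedge df_p$ satisfies $\nabla\Psi=(\sum a_{ii})\Psi$.

By Lemma 3.1(a), the $df_i(Q)$ span $\mathfrak n_1\otimes F$ for a $K$-subspace $\mathfrak n_1\subset\mathfrak n$. The invariant vector fields annihilated by $\mathfrak n_1$ preserve the ideal of $V_1$, and they form a space of dimension $\dim V_1$. In characteristic zero, the stabilizer of $V_1$ therefore has dimension at least $\dim V_1$. So $V_1$ is an orbit of a connected subgroup $E'\subset E$. Projecting to $G$ proves the first assertion.

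If $y$ is generic, then $E'$ surjects onto $G$. In that case $E/E'$ is a vector group with dense torsion, so $E'=E$. ∎

Thus for integral generic $y$ we have $K(G)\subset K(V)\subset F$, and $\xi=\delta$ on $K(V)$.

## 5. Bounding multiplicities

**Lemma 5.1.** *Let $y$ be integral and generic, and let $w=\bar v$. If $y\in G(O_w)$, then $w$ is trivial on $K(G)$.*

*Proof.* By property 2, $w$ has a centre $x$ on $V$. Its maximal ideal is $\xi$-stable by Lemma 2.1(a). Suppose that $x$ is not the generic point. In the notation of (4.1), we then have $p\ge1$ and $\gamma:=\min_iw(f_i)>0$. Put $a=\sum a_{ii}$ and
$$\Psi=df_1\wedge\dots\wedge df_p,\qquad\Theta=\sum_i(-1)^{i-1}f_i\,df_1\wedge\dots\wedge\widehat{df_i}\wedge\dots\wedge df_p.$$
The $df_i$ are independent modulo $\mathfrak m$, so $w(\Psi)=0$ and $w(\Theta)=\gamma$.

Both expressions are alternating and multilinear in the pairs $(f_i,df_i)$. The terms $f_j\,da_{ij}$ in (4.1) have valuation at least $\gamma$. The Leibniz rule therefore gives
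$$w(\nabla\Psi-a\Psi)\ge\gamma,\qquad w(\nabla\Theta-a\Theta)\ge2\gamma.$$
Lemma 3.1(b) now gives $\gamma=0$, a contradiction. ∎

Consider the following situation.

> **(∗)** $X'$ is a smooth projective $K$-variety of dimension $q\ge1$ with $K(X')\subset F$, and $D_0'\le D'$ are SNC divisors on it. No ordinary $v$ has its centre in $D_0'$. There is a dominant, generically finite morphism $\alpha:X'\setminus D_0'\to G$.

The resulting point $y\in G(F)$ is integral and generic. Let $\omega$ be the pullback of a nonzero invariant $q$-form on $G$. Logarithmic forms pull back to logarithmic forms, so $\omega$ is a nonzero section of $K_{X'}+D'$. Let $R\ge0$ be its divisor as such a section.

**Proposition 5.2.** *In situation (∗), the centre of $\bar v$ on $X'$ lies outside $R$ for every $v$. Hence $\lambda_R(v)\in\Delta_v^+$.*

*Proof.* Put $w=\bar v$. Trivialize the $T$-torsor $G\to A$ near the centre of $w$ on $A$, so that characters of $T$ become rational functions on $G$. The characters of valuation zero form a saturated sublattice $\Lambda$.

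Let $G'$ be the quotient of $G$ by the subtorus on which $\Lambda$ is trivial. The image of $y$ in $G'$ is integral and generic, and it lies in $G'(O_w)$. By Lemma 5.1, $w$ is trivial on $K(G')$.

Let $u_1,\dots,u_l$ be a basis of a complement of $\Lambda$. Then $K(G)=K(G')(u_1,\dots,u_l)$, and the values $w(u_i)$ are linearly independent over $\mathbb Q$. Let $x_1,\dots,x_{q-l}$ be a transcendence basis of $K(G')/K$. Then
$$\omega=b\,dx_1\wedge\dots\wedge dx_{q-l}\wedge\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_l}{u_l},\qquad b\in K(G')^\times.$$

Let $\partial_1,\dots,\partial_q$ be the $K$-derivations of $K(X')$ dual to these $1$-forms. We claim that $w(\partial_if)\ge w(f)$ for all $f\in K(X')$.

Order $\mathbb Q^l$ by means of the $w(u_i)$. The Hahn series field $\overline{K(G')}((u^{\mathbb Q^l}))$ is an algebraically closed valued extension of $(K(G),w)$. All extensions of a valuation to an algebraic closure are conjugate. So $(K(X'),w)$ embeds in the Hahn field as a valued field over $K(G)$. The derivations $\partial/\partial x_j$ and $u_i\partial/\partial u_i$ act termwise on Hahn series and do not lower the valuation. Derivations extend uniquely to algebraic extensions, so the claim follows.

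At the centre of $w$, the bundle $K_{X'}+D'$ has a generator $\omega_0$ that is a wedge of forms $dz$ and $dz/z$, with each $z$ regular there. By the claim, $w(\omega_0(\partial_1,\dots,\partial_q))\ge0$.

Write $\omega=f\omega_0$, so that $f$ is a local equation of $R$. Then $b=f\,\omega_0(\partial_1,\dots,\partial_q)$ and $w(b)=0$. Hence $w(f)=0$, and $f$ is a unit at the centre. ∎

## 6. The gcd estimate

**Proposition 6.1.** *Let $y\in G(F)$ be integral and generic, with $\dim G\ge1$. Let $Z\subset V$ be closed of codimension at least $2$. For each $\eta>0$ there is an internal function $\psi\gtrsim0$ with $\int\psi\le\eta$, such that $\psi(v)\ge1$ for every ordinary $v$ with centre in $Z$.*

*Proof.* **Step 1: a compactification.** The map $V/T\to A$ is a $W$-torsor, and $V=G\times_A(V/T)$. The functions on $V/T$ that are affine on each fibre form a vector bundle on $A$. Its pullback $\mathcal E$ to $\overline G$ is an extension of $W^\vee\otimes\mathcal O$ by $\mathcal O$.

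Let $\overline V=\operatorname{Proj}\operatorname{Sym}\mathcal E$, with hyperplane at infinity $V_\infty$. Then $\overline V\setminus V_\infty=\overline G\times_A(V/T)$. By property 3, no $v^\circ$ has its centre in $V_\infty$. Hence
$$h(V_\infty)=0.\tag{6.1}$$

The derivation $\xi$ is regular on $\overline V\setminus V_\infty$. Indeed, locally over $A$ this variety is $(\mathbb P^1)^\rho\times(V/T)$, with coordinates $u_i$ on the first factor. Since $\xi$ commutes with the torsion of $T$, it preserves the regular functions on $V/T$, and each $\xi u_i/u_i$ is such a function. So there is $\kappa\in\mathbb N$ with $\xi\mathcal O_{\overline V}\subset\mathcal O(\kappa V_\infty)$.

**Step 2: dimensions.** Fix an ample bundle $L$ on $\overline G$, with Hilbert polynomial $\mathsf p$. Put $r=\dim W$ and $\mathcal O(m,M)=L^m\otimes\mathcal O(MV_\infty)$. The bundle $\operatorname{Sym}^M\mathcal E$ is an iterated extension of trivial bundles. So for all large $m$ and all $M\ge0$, the bundle $\mathcal O(m,M)$ has no higher cohomology, and
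$$\beta(m,M):=h^0(\mathcal O(m,M))=\mathsf p(m)\binom{M+r}{r}.$$

Choose two general sections of a sufficiently ample $\mathcal O(m_1,M_1)$ that vanish on $Z$. They cut out a complete intersection $Z'\supset Z$ of codimension two, possibly empty. For large $m$ and $M$, the Koszul complex gives
$$h^0(Z',\mathcal O(m,M))=\beta(m,M)-2\beta(m-m_1,M-M_1)+\beta(m-2m_1,M-2M_1).$$

**Step 3: an auxiliary section.** Locally put $\theta=z^\kappa\xi$, where $z$ is an equation of $V_\infty$. Define
$$\mathcal I_i=\{f:\theta^jf\in\mathcal I_{Z'}\text{ for }0\le j<i\}.$$
By the Leibniz rule, these are ideals, and they do not change when $\theta$ is multiplied by a unit. For the same reason, $f\mapsto\theta^if\otimes z^{-i\kappa}$ defines a global $\mathcal O$-linear injection
$$\mathcal I_i/\mathcal I_{i+1}\hookrightarrow\mathcal O_{Z'}(i\kappa V_\infty).$$
Thus for every $\tau\in\mathbb N$,
$$h^0(\mathcal I_\tau(m,M))\ge\beta(m,M)-\sum_{i<\tau}h^0(Z',\mathcal O(m,M+i\kappa)).$$

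Divide by $\binom{M+r}r$ and let $M\to\infty$. The right side tends to
$$\mathsf p(m)-\tau\big(\mathsf p(m)-2\mathsf p(m-m_1)+\mathsf p(m-2m_1)\big)=\mathsf p(m)\big(1-O(\tau/m^2)\big).$$
Take $\tau=\lceil m^{3/2}\rceil$ with $m$ large, and then take $M$ large. We obtain a nonzero section $\sigma$ of $\mathcal I_\tau(m,M)$.

**Step 4: conclusion.** Put $\psi=\lambda_{\operatorname{div}\sigma}/\tau\gtrsim0$. By (6.1), $\int\psi=m\,h(L)/\tau$, which is at most $\eta$ for large $m$.

Let $v$ be ordinary with centre in $Z$, and let $f$ be a local equation of $\sigma$ there. Then $v(\delta^jf)>0$ for all $j<\tau$. By Lemma 2.1(b), this forces $v(f)\ge\tau$. ∎

## 7. Proof of Theorem B

**Proposition 7.1.** *In situation (∗), let $\chi\ge0$ be an internal function with $\chi(v)\ge1$ for every ordinary $v$ centred in $D'$. Then $h(K_{X'}+D')\le\int\chi$.*

*Proof.* Choose a reduced divisor $\Gamma\subset G$ containing $\alpha(R\setminus D_0')$. Let $\Gamma_0\subset G$ be the closure of the union of the following sets:

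- the singular locus of $\Gamma$;
- the image of the singular locus of $(\alpha^{-1}\Gamma)_{\rm red}$;
- the images of the components of $\alpha^{-1}\Gamma$ that $\alpha$ contracts.

Then $\Gamma_0$ has codimension at least $2$.

Let $b$ denote a local equation of $\Gamma$. The equations $b=\xi b=0$ define a closed subset $\mathrm{Tan}\subset V$.

No ordinary $v$ is centred on a divisorial component of $\mathrm{Tan}$. To see this, let $f$ be a local equation of such a component. Since $V\to G$ is smooth, $b$ is a uniformizer at its generic point. So $f$ divides $\xi f$. If $v$ were centred there, we would have $v(\delta f)\ge v(f)>0$, contrary to Lemma 2.1(b).

Let $Z\subset V$ be the union of the preimage of $\Gamma_0$ and the components of $\mathrm{Tan}$ of codimension at least $2$. We claim that
$$\lambda_R(v)\le\chi(v)\quad\text{for ordinary $v$ whose centre on $V$ is not in $Z$.}\tag{7.1}$$

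Let $x$ be the centre of $v$ on $X'$. If $x\notin R$, there is nothing to prove. Otherwise $\alpha(x)\in\Gamma\setminus\Gamma_0$. Near $x$, the set $\alpha^{-1}\Gamma$ is a smooth divisor $\{z=0\}$ that $\alpha$ does not contract. Write $\alpha^*b=(\text{unit})\,z^e$. By Riemann–Hurwitz, $R$ has local equation $z^e$ if $\{z=0\}\subset D'$, and $z^{e-1}$ otherwise.

The centre of $v$ on $V$ is outside $\mathrm{Tan}$, so $v(\delta b)=0$. Lemma 2.1(b) gives $e\,v(z)=v(b)=1$, and therefore $e=v(z)=1$. Since $x\in R$, we must have $\{z=0\}\subset D'$. Thus $\lambda_R(v)=1\le\chi(v)$, which proves (7.1).

By Proposition 5.2 and Lemma 2.2(b), there is $\mu\in\mathbb N$ with $\lambda_R(v)\le\mu$ for all ordinary $v$. For all other $v$ we have $\lambda_R(v)\in\Delta_v$. Take $\psi$ from Proposition 6.1. Then
$$\lambda_R\lesssim\chi+\mu\psi,$$
so $h(R)\le\int\chi+\mu\eta$. Since $\mu$ does not depend on $\eta$, we may let $\eta\to0$. ∎

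**Reduction to (∗).** The inclusions $k_0(\mathcal X)\subset F$ and $k_0(Y)\subset K$ define an $F$-point of $\mathcal X\times_Y\operatorname{Spec}K$. Let $X'$ be a resolution of its closure over $K$, and let $j:X'\to\mathcal X$ be the natural map. Then $K(X')=K\cdot k_0(\mathcal X)\subset F$. Choose the resolution so that $D'=(j^{-1}\mathcal D)_{\rm red}$ is SNC, and put $D_0'=(j^{-1}\mathcal D_0)_{\rm red}$.

For every line bundle $\mathcal N$ on $\mathcal X$,
$$h(j^*\mathcal N)=\lim\frac{\deg\varphi_n^*\mathcal N}{\ell_n}.\tag{7.2}$$
This is immediate from the definitions when $\mathcal N$ is very ample, and it follows in general by additivity.

Let $\chi$ be the internal function given by the indicator functions of the sets $\varphi_n^{-1}\mathcal D$. If $v$ lies over $(p_n)$, its centre on $\mathcal X$ lies in a given closed set exactly when $\varphi_n(p_n)$ does for almost all $n$. So $\chi$ satisfies the hypothesis of Proposition 7.1. By Lemma 2.1(b), no ordinary $v$ is centred in $D_0'$.

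Suppose that $\dim X'\geq 1$. The hypothesis of Theorem B gives a morphism from $X'\setminus D_0'$ to a semiabelian variety over $K$. It is generically finite onto its image, because the generic point of $X'$ lies over the generic point of a component of the geometric generic fibre of $\pi$.

The corresponding $F$-point is integral. By Proposition 4.2, the closure of the image is a translate of a semiabelian subvariety $G$. After translating by a $K$-point, we are in situation (∗). Hence
$$h(K_{X'}+D')\le\int\chi.\tag{7.3}$$
If $X'$ is a point, (7.3) is trivial.

**Adjunction.** We claim that $K_{X'}+D'-j^*(K_{\mathcal X}+\mathcal D)$ has a nonzero section.

Spread $(X',D',j)$ out to a smooth projective family $\mathcal X'\to S$ with a relative SNC divisor $\mathcal D'$. Here $S$ is a smooth $k_0$-variety with $k_0(Y)\subset k_0(S)\subset K$. We obtain a dominant morphism $j:\mathcal X'\to\mathcal X$ with $j^{-1}\mathcal D=\mathcal D'$ as sets, and $k_0(\mathcal X')=k_0(S)\cdot k_0(\mathcal X)$.

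After shrinking $S$, choose regular functions $x_1,\dots,x_l$ on $S$ that form a transcendence basis of $k_0(\mathcal X')$ over $k_0(\mathcal X)$. Then
$$\omega\mapsto j^*\omega\wedge dx_1\wedge\dots\wedge dx_l$$
is a nonzero map $j^*(K_{\mathcal X}+\mathcal D)\to K_{\mathcal X'}+\mathcal D'$. Restricting to the generic fibre and extending scalars to $K$ proves the claim.

Combining the claim with (7.2) and (7.3), we get
$$\lim\frac{\deg\varphi_n^*(K_{\mathcal X}+\mathcal D)}{\ell_n}\le h(K_{X'}+D')\le\lim\frac{\#\varphi_n^{-1}\mathcal D}{\ell_n}<\infty.$$
This contradicts (2.1). Theorems B and A are proved. ∎

## 8. Proofs of the corollaries

**Corollary C.** In Theorem B, take $\mathcal D_0=\mathcal D$ and suppose that $K_{\mathcal X}+\mathcal D$ is big on the generic fibre. Then $m(K_{\mathcal X}+\mathcal D)+m'\pi^*\mathcal M-\mathcal L$ is effective for some positive integers $m,m'$. Take $\varepsilon=1/(2m)$, and enlarge $Z$ to contain this effective divisor. We obtain
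$$\deg\varphi^*\mathcal L\le c\big(g(C)+1+\#\varphi^{-1}\mathcal D+\deg(\pi\varphi)^*\mathcal M\big).\tag{8.1}$$
With $Y=B$, this is case 1.

In case 2, we may assume that the quasi-Albanese image of $U=X\setminus D$ is a curve. This curve generates a semiabelian variety of dimension at least $2$. So the normalization $U_1$ of its closure is a curve of log general type.

The statement is unaffected by a finite extension of $k(B)$ or by blowing up points of $D$. So we may extend $U\to U_1$ to smooth projective models $\mathcal X\to Y\to B$ with SNC boundaries. The preimage of the boundary of $Y$ lies in the union of $\mathcal D$ and finitely many fibres over $B$.

Since $K_X+D$ is big, the components of the geometric generic fibre of $U\to U_1$ are curves of log general type. Such curves have maximal quasi-Albanese dimension. Now (8.1) for $Y\to B$ bounds $\deg(\pi\varphi)^*\mathcal M$ by a constant times $g(C)+\#\varphi^{-1}\mathcal D+e$, outside a proper closed subset. Substitute this into (8.1) for $\mathcal X\to Y$, and divide by $e$. ∎

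**Corollary D.** Let $f:X\to\overline G$ be a log resolution of $Z_0$, $D_1$ and $\partial G$, and put $D_0=(f^{-1}\partial G)_{\rm red}$. Outside a proper closed subset, ample heights on $X$ are bounded by a multiple of $h\circ f+1$.

The pair $(\overline G,\partial G)$ is SNC, its strata are the $G$-orbits, and $K_{\overline G}+\partial G\sim0$. So $K_X+D_0\sim R$ for an effective divisor $R$ that contains every exceptional divisor whose image is not an orbit closure.

Let $\widetilde D_1$ be the strict transform of $D_1$. By the hypothesis on orbits, there is $m\geq1$ with
$$f^{-1}Z_0\le mR,\qquad f^*D_1\le\widetilde D_1+mR.$$
Theorem A with $D=D_0$ bounds $h_R$, and this gives the first inequality. Theorem A with $D=D_0+\widetilde D_1$ bounds $h_{R+\widetilde D_1}-N^{(1)}(D_1,\cdot)$. Adding $m-1$ times the bound for $h_R$, and rescaling $\varepsilon$, gives the second. ∎

## References

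- [Bu] A. Buium, *Differential Algebra and Diophantine Geometry*, Hermann, 1994.
- [CT] L. Capuano, A. Turchet, Lang–Vojta conjecture over function fields for surfaces dominating $\mathbb G_m^2$, *Eur. J. Math.* 8 (2022).
- [CZ1] P. Corvaja, U. Zannier, Some cases of Vojta's conjecture on integral points over function fields, *J. Algebraic Geom.* 17 (2008).
- [CZ2] P. Corvaja, U. Zannier, Algebraic hyperbolicity of ramified covers of $\mathbb G_m^2$, *J. Differential Geom.* 93 (2013).
- [D] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.
- [DZ] P. Dolce, F. Zucconi, Uniform bounds for singularities of curves in abelian varieties, arXiv:2612.13526.
- [G1] G. Gao, arXiv:2511.17010. See also J. Xie, Recent progress on the geometric Bombieri–Lang conjecture, arXiv:2607.02165.
- [G2] G. Gao, GCD and ABC inequalities for abelian varieties over function fields, arXiv:2610.20379.
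- [GGW] C. Gasbarri, J. Guo, J. T.-Y. Wang, Campana conjecture for coverings of toric varieties over function fields, arXiv:2401.13186.
- [GNSW] J. Guo, K. D. Nguyen, C.-L. Sun, J. T.-Y. Wang, Vojta's abc conjecture for algebraic tori and applications over function fields, arXiv:2106.15881.
- [K] N. Katz, Nilpotent connections and the monodromy theorem, *Publ. Math. IHÉS* 39 (1970).
- [PZ] A. Pillay, M. Ziegler, Jet spaces of varieties over differential and difference fields, *Selecta Math.* 9 (2003).
- [S] On Serre's uniformity question and the Bombieri–Lang conjecture, arXiv:2612.13015.
- [T] A. Turchet, Fibered threefolds and Lang–Vojta's conjecture over function fields, *Trans. Amer. Math. Soc.* 369 (2017).
- [V] P. Vojta, A more general abc conjecture, *Int. Math. Res. Not.* (1998).
- [XY] J. Xie, X. Yuan, The geometric Bombieri–Lang conjecture for ramified covers of abelian varieties, arXiv:2308.08117.
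- [Y1] K. Yamanoi, Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties, *Forum Math.* 16 (2004).
- [Y2] K. Yamanoi, Holomorphic curves in algebraic varieties of maximal Albanese dimension, *Internat. J. Math.* 26 (2015).
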